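\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\eps{\varepsilon}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\ord{ord}

\begin{document}

\title{On the irrationality of Seshadri constants\\ of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which real numbers are Seshadri constants of abelian varieties. On abelian surfaces these constants are rational. Our first result shows that in higher dimension their degree over $\Q$ is unbounded: every odd root of a positive rational number occurs, up to an integer factor, on a principally polarized abelian variety. Our second result determines the rational values: every rational number $\ge2$ occurs.
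\end{abstract}

\section{Introduction}

The local positivity of an ample line bundle $L$ at a point $x$ of a smooth projective variety $X$ is measured by the \emph{Seshadri constant}
\[
\eps(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC}\,,
\]
where $C$ runs through irreducible curves. If $X$ is an abelian variety, then the point is irrelevant and one writes $\eps(L)$. We are concerned with the arithmetic nature of this number. There is one general restriction: $\eps(L)^k$ is rational for some $k\le\dim X$, see \cite[Prop.~4]{Ste}. For abelian surfaces, Bauer and Szemberg \cite{BS98} proved that $\eps(L)$ itself is rational, and Bauer, Grimm and Schmidt \cite{BGS} related its integrality to elliptic curves. The constants of principally polarized threefolds \cite{BS01} and of hyperelliptic Jacobians \cite{Deb,Laz} are rational as well.

On other varieties, irrational Seshadri constants were found recently by Laface and Ugaglia \cite{LU1}, see also \cite{Rol}. Moreover, by a theorem of OpenAI \cite{OAI}, Seshadri constants at many very general points attain the volume bound, which is usually irrational. These results concern points in general position, whereas on an abelian variety nothing is gained by moving a single point. We show that Seshadri constants of abelian varieties can nevertheless be very far from rational:

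\begin{introtheorem}\label{thm:roots}
Let $t>0$ be a real number such that $t^n\in\Q$ for some odd positive integer $n$. Then there is a principally polarized abelian variety $(X,\Theta)$ such that $\eps(\Theta)$ is an integer multiple of $t$.

In particular, for every odd $n$ there is a principally polarized abelian variety whose Seshadri constant is an algebraic number of degree $n$.
\end{introtheorem}

So for numbers of odd degree the restriction above is, up to scaling, the only one. For rational numbers no scaling is needed, and the list of values can be given in full:

\begin{introtheorem}\label{thm:rational}
For a rational number $t$ the following statements are equivalent:
\begin{itemize}
\item[\rm(i)] $t=\eps(L)$ for an ample line bundle $L$ on an abelian variety.
\item[\rm(ii)] $t=\eps(\Theta)$ for a principal polarization $\Theta$.
\item[\rm(iii)] $t\ge2$, or $t=\frac{12}7$, or $t=\frac{2g}{g+1}$ for an integer $g\ge1$.
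\end{itemize}
\end{introtheorem}

The main point of Theorem~\ref{thm:rational} is that all rational numbers $t\ge2$ occur. The values below $2$ on principally polarized varieties are known from \cite{BS01,Deb,Ste} together with the recent proof of the $\Gamma_{00}$ conjecture by Grushevsky and Shatsila \cite{GS}. For comparison, every positive rational number is a Seshadri constant on some surface \cite[Prop.~2.1]{BS11}.

Both theorems come from one construction. We take abelian covers $C_1,\dots,C_n$ of $\PP^1$, colour their ramification points by elements of a finite group, and form a quotient $A$ of $\prod J(C_i)$ in which ramification divisors of equal colour become equal. The prototype is Lazarsfeld's curve in a hyperelliptic Jacobian \cite{Laz}, which has a branch at the origin for each Weierstrass point. In Section~\ref{sec:reduction} we show that curves of bounded Seshadri quotient in $A$ come from products of boundedly many $C_i$. This already gives Theorem~\ref{thm:rational}. For Theorem~\ref{thm:roots} we choose the colours so that the points of $C_1\times\dots\times C_n$ lying over one point of $A$ behave like very general points, to which \cite{OAI} applies. The main work is to show that all the other products give larger quotients.

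The varieties obtained are special and of very large dimension, and the method does not reach even roots (Remark~\ref{rem:even}). All varieties are defined over $\C$.

\section{Background}

We collect here the facts about Seshadri constants that are needed below. General references are \cite[Chapt.~5]{PAG} and \cite{BL}.

\paragraph{\it Parametrized curves.}
The letter $\Gamma$ always denotes a smooth irreducible projective curve. Let $Y$ be a smooth projective variety and $\psi:\Gamma\to Y$ a non-constant morphism. For $\gamma\in\Gamma$ let $\ord_\gamma(\psi)$ be the vanishing order at $\gamma$ of the pull-back of the maximal ideal of $\psi(\gamma)$. For a finite set $S\subset Y$ and an ample line bundle $L$ put
\[
\mult_S(\psi)=\sum_{\psi(\gamma)\in S}\ord_\gamma(\psi),\qquad
\eps(L,S)=\inf_\psi\frac{\deg\psi^*L}{\mult_S(\psi)}\,.
\]
The quotient is unchanged if $\Gamma$ is replaced by a finite cover. If $f\circ\psi$ is non-constant, then $\ord_\gamma(f\circ\psi)\ge\ord_\gamma(\psi)$, with equality when $f$ is unramified. Hence if $f:Y\to A$ is a finite morphism to an abelian variety which maps $S$ to one point, if $L$ is ample on $A$, and $n=\dim Y$, then
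\begin{equation}\label{eq:volume}
\eps(L)\le\eps(f^*L,S)\le\bigl((f^*L)^n/|S|\bigr)^{1/n}.
\end{equation}
The second inequality is the volume bound.

\paragraph{\it Very general points.}
We use the following special case of \cite[Thm.~1.1]{OAI}. Complete proofs are also given in \cite[Thm.~1.1]{Ito} and \cite[Thm.~1]{LU2}.

\begin{thm}\label{thm:nagata}
Let $n\ge3$. If $R$ is sufficiently large and $S$ consists of $R$ very general points of $(\PP^1)^n$, then $\eps(\mathcal O(1,\dots,1),S)=(n!/R)^{1/n}$.
\end{thm}

We also use that an $\mathbb R$-Cartier divisor which is nef on one fibre of a projective morphism with irreducible base is nef on a very general fibre \cite[Prop.~1.4.14]{PAG}.

\paragraph{\it Principal polarizations.}
The classical gluing of complementary polarizations allows us to ignore the type of the polarization.

\begin{proposition}\label{prop:principal}
For every polarized abelian variety $(A,L)$ there is a principally polarized abelian variety $(X,\Theta)$ with $\eps(\Theta)=\eps(L)$.
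\end{proposition}

\begin{proof}
Let $(d_1,\dots,d_g)$ be the type of $L$, and $d=d_g$. By \cite{Laz}, the Seshadri constant of a very general principal polarization tends to infinity with the dimension. Pulling back by an isogeny, we find $(A',L')$ of type $(1,\dots,1,d_1,\dots,d_g)$ with $\eps(L')\ge d^2\eps(L)$. The graph $K$ of an anti-symplectic isomorphism $K(L)\to K(L')$ is maximal isotropic, so $L\boxtimes L'$ descends to a principal polarization $\Theta$ on $X=(A\times A')/K$. As $A$ embeds in $X$ with $\Theta|_A\equiv L$, we have $\eps(\Theta)\le\eps(L)$.

Multiplication by $d$ induces homomorphisms $f:X\to A$ and $f':X\to A'$ with $d^2\Theta\equiv f^*L+f'^*L'$. An irreducible curve through $0$ which is not contained in $A$ is not contracted by $f'$. Its Seshadri quotient is therefore at least $\eps(L')/d^2\ge\eps(L)$.
\end{proof}

\section{Coloured covers of the line}\label{sec:covers}

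This section sets up the abelian varieties that are used in both theorems.

\paragraph{\it A lattice.}
Let $N\ge2$ be a power of $2$, let $\zeta=e^{2\pi i/N}$, and let $G=(\Z/N)^r$ with generators $\sigma_1,\dots,\sigma_r$. In $\Z[G]$ consider
\[
\nu_l=1+\sigma_l+\dots+\sigma_l^{N-1},\qquad \nu=\prod_l\nu_l,\qquad
h=\prod_l(N-\nu_l),\qquad \eta=\prod_l(1-\sigma_l),
\]
and put $\Lambda=\Lambda_r=\Z[G]/(\nu_1,\dots,\nu_r)$. Viewing $\Z[G]$ as an $r$-fold tensor power, one sees that $\Lambda$ is a free abelian group, that $(\nu_1,\dots,\nu_r)$ is the annihilator of both $h$ and $\eta$, and that $\eta\Z[G]$ is the annihilator of $(\nu_1,\dots,\nu_r)$. Call a character $\chi$ of $G$ \emph{regular} if $\chi(\sigma_l)\ne1$ for all $l$. Then
\[
Q(\alpha)=(N-1)^{-r}\sum_{\chi\text{ regular}}|\chi(\alpha)|^2
\]
is a positive definite quadratic form on $\Lambda$. Write a non-zero $\alpha\in\Lambda$ as an integer multiple of an indivisible element $\alpha'$. We call the index $l$ \emph{bad} for $\alpha$ if $\alpha'$ lies in the ideal $(2,1-\sigma_l)$, and \emph{good} otherwise. Let $s(\alpha)$ be the number of bad indices. It is zero if $\alpha'\in\pm G$.

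\begin{lemma}\label{lem:lattice}
Let $0\ne\alpha\in\Lambda$.
\begin{itemize}
\item[\rm(a)] If $l$ is good for $\alpha$, then $\chi(\alpha)\ne0$ for some regular $\chi$ with $\chi(\sigma_l)=\zeta$.
\item[\rm(b)] If $N\ge8$, then either $\alpha\in\pm G$ and $Q(\alpha)=1$, or $Q(\alpha)\ge\frac32$.
\item[\rm(c)] If $N\ge8$, then $s(\alpha)\le Q(\alpha)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is indivisible. Write $\alpha=\sum_{i=0}^{N-1}v_i\sigma_r^i$, where the $v_i\in\Lambda_{r-1}$ are unique up to a common summand.

(a) Say $l=r$. If all the characters in question vanish on $\alpha$, then $\sum\zeta^iv_i=0$ in $\Lambda_{r-1}\otimes\C$, so $v_i=v_{i+N/2}$ for $i<N/2$. Then $\alpha$ is a multiple of $1+\sigma_r^{N/2}\in(2,1-\sigma_r)$.

(b) We use induction on $r$, starting from $\Lambda_0=\Z$, and the identity
\[
Q(\alpha)=\frac1{N-1}\sum_{i<j}Q(v_i-v_j).
\]
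A non-constant $N$-tuple has at least $2(N-2)\ge\frac32(N-1)$ pairs of distinct entries, unless all entries but one agree, in which case it has $N-1$. In the first case $Q(\alpha)\ge\frac32$. In the second case $\alpha=v\sigma_r^i$ with $v\in\Lambda_{r-1}$ and $Q(\alpha)=Q(v)$.

(c) We show by induction that $Q(\alpha)\ge(\frac32)^s$ whenever $\alpha\notin2\Lambda$ lies in $s$ of the ideals $(2,1-\sigma_l)$. This suffices, as $(\frac32)^s\ge s$. The tuple $(v_i)$ is non-constant modulo $2$. If $\alpha\in(2,1-\sigma_l)$ with $l<r$, then the same holds for all $v_i-v_j$. If $\alpha\in(2,1-\sigma_r)$, then $\sum v_i\equiv0$ modulo $2$, and as $N$ is even it is impossible that all entries but one agree modulo $2$. The claim follows by applying the induction hypothesis to the differences $v_i-v_j\notin2\Lambda_{r-1}$.
\end{proof}

\paragraph{\it Colours.}
Let $T$ be a finite abelian group and $M$ a positive multiple of $N$. A \emph{colour list} is a list of pairs $(l,c)$, where $1\le l\le r$ and $c:\Lambda\to T$ is a homomorphism vanishing on $(1-\sigma_l)\Lambda$, and where each index $l$ occurs $M/N$ times. To every entry we attach a \emph{block} of $N$ points of $\C$, all these points being distinct. For such a point $a$ we denote the entry by $(l_a,c_a)$. Let $x:C\to\PP^1$ be the smooth connected $G$-cover
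\[
y_l^N=f_l(x):=\prod_{l_a=l}(x-a),\qquad l=1,\dots,r,
\]
where $\sigma_l$ multiplies $y_l$ by $\zeta$. It is branched exactly at the $rM$ points $a$, with local monodromy $\sigma_{l_a}$. The points of $C$ over $a$ are called \emph{marked points} of index $l_a$. We write $H=x^*(\infty)$.

Choose a simple arc in $\C$ through all branch points, starting and ending at branch points, along which the points of each block are consecutive. Lift it to $C$, and let $\tilde a$ be the point of the lift over $a$. The \emph{colour} of the marked point $\sigma\tilde a$, for $\sigma\in G$, is $c_a(\sigma)$. This is well defined, and we extend it additively to \emph{marked divisors}, that is, divisors supported on marked points. Note that $h$ and $\eta$ annihilate every marked divisor.

\begin{lemma}\label{lem:colour}
Let $J$ be the Jacobian of $C$ and $K=\sum_l\nu_lJ$. A marked divisor $Z$ of degree zero whose class lies in $K$ has colour zero.
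\end{lemma}

\begin{proof}
The arc defines a cell decomposition of $C$. Its vertices are the marked points, and its edges are the $G$-translates of the segments $e_j$ of the lifted arc. Choose a chain $z=\sum z_je_j$, with $z_j\in\Z[G]$, whose boundary is $Z$. After subtracting a cycle, $\int_z\in H^0(\Omega_C)^*$ lies in the tangent space of $K$, which is annihilated by $h$. So $hz$ is a cycle with vanishing periods, hence a boundary.

Suppose that $e_j$ joins two blocks. The monodromy around all preceding branch points is trivial, so the translates of $e_j$ have coefficient zero in the boundary of every $2$-cell. Thus $hz_j=0$, which means that $z_j$ vanishes in $\Lambda$, and so $\partial(z_je_j)$ has colour zero. If $e_j$ lies within a block with entry $(l,c)$, then $\partial(z_je_j)$ has colour $c(z_j)-c(z_j)=0$.
\end{proof}

\paragraph{\it The abelian variety.}
Take $n$ coloured covers $C_1,\dots,C_n$ with the same $G$, $T$, $M$ and with disjoint sets of branch points, and let $J_i$, $K_i$ be as above. Let $A$ be the quotient of $\prod J_i/K_i$ by the classes of those tuples $(Z_1,\dots,Z_n)$ of marked divisors of degree zero whose colours add up to zero. These classes form a finite group, because $h$ acts on $J_i/K_i$ as $N^r$. Both $h$ and $\eta$ induce homomorphisms $A\to\prod J_i$ with finite kernel. We put
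\[
L=h^*\Theta,
\]
where $\Theta$ is the product of the canonical polarizations. The class $L-\eta^*\Theta$ is nef, since $|\chi(\eta)|\le N^r=\chi(h)$ for regular $\chi$.

Let $\iota_i:C_i\to J_i$ be an Abel--Jacobi map. Each $\alpha\in\Lambda$ gives a map $\alpha\iota_i:C_i\to A$. For an endomorphism $\beta$ of $J_i$ with Rosati adjoint $\beta'$, the degree of $(\beta\iota_i)^*\Theta$ is half the trace of $\beta'\beta$ on $H^1(C_i,\C)$. Every regular character occurs there $rM-2$ times. Therefore
\begin{equation}\label{eq:delta}
\deg(\alpha\iota_i)^*L=\delta\,Q(\alpha),\qquad\text{where}\quad\delta=\tfrac12N^{2r}(N-1)^r(rM-2).
\end{equation}

A \emph{pattern} of length $k\ge1$ is a sequence $\tau=((i_1,\alpha_1),\dots,(i_k,\alpha_k))$, considered up to order, with $1\le i_j\le n$ and $0\ne\alpha_j\in\Lambda$. It defines a morphism
\[
\varphi_\tau:Y_\tau=C_{i_1}\times\dots\times C_{i_k}\to A,\qquad
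(p_j)\mapsto\sum\alpha_j\iota_{i_j}(p_j).
\]
The colour of a tuple $(p_j)$ of marked points is the sum of the colours of the $\alpha_jp_j$. By Lemma~\ref{lem:colour}, \emph{two marked tuples have the same image under $\varphi_\tau$ if and only if they have the same colour}. For $u\in T$ let $S_\tau(u)$ be the set of marked tuples of colour $u$ in which the index of each $p_j$ is good for $\alpha_j$. Let $S_\tau^\circ(u)$ be the subset where the $x(p_j)$ are pairwise distinct.

\section{Curves of bounded Seshadri quotient}\label{sec:reduction}

We now reduce the computation of $\eps(L)$ to finitely many patterns. The first step uses singular translates of the theta divisor, as in the study of the surface $C-C$ in \cite{Wel}.

\begin{proposition}\label{prop:reduction}
Fix $N,r,n$ and a positive integer $t_0$. There are constants $M_0,c_0$ and a finite set $\mathcal P$ of patterns, depending only on these data, with the following property. Suppose that $M\ge M_0$ and that $\psi:\Gamma\to A$ is non-constant with $\deg\psi^*L<t_0\mult_0(\psi)$. Then, after passing to a finite cover of $\Gamma$, there are $\tau\in\mathcal P$, $u\in T$ and $p=(p_1,\dots,p_k):\Gamma\to Y_\tau$ with all $d_j=\deg p_j$ positive, such that
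\begin{align}
\deg\psi^*L&\ge\sum_j\bigl(\delta\,Q(\alpha_j)-c_0\bigr)d_j,\label{eq:degree}\\
\mult_0(\psi)&\le\mult_{S^\circ_\tau(u)}(p)+\sum_j\bigl(N^rM\,s(\alpha_j)+c_0\bigr)d_j.\label{eq:mult}
\end{align}
If $i_1,\dots,i_k$ are pairwise distinct, then both inequalities hold with $0$ in place of $c_0$.
\end{proposition}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $N,r,n,t_0$, and $M$ is large.

\emph{Step 1.} Let $\psi_i:\Gamma\to J_i$ be the components of $\eta\psi$. If $\psi_i$ is non-zero, then it is non-constant and $\deg\psi_i^*\Theta<t_0\mult_0(\psi_i)$. Let $E$ be an effective divisor on $C_i$ with $\deg(t_0H+E)=g(C_i)-1$. By Riemann's singularity theorem, the theta divisor $\{\xi: h^0(\xi+t_0H+E)>0\}$ has multiplicity greater than $t_0$ at the origin, so it contains $\psi_i(\Gamma)$. As $E$ may be taken general, $h^0(\xi+t_0H)>0$ for all $\xi\in\psi_i(\Gamma)$.

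On a finite cover of $\Gamma$, the map $\psi_i+t_0H$ is therefore a sum of $t_0|G|$ morphisms $\Gamma\to C_i$. Two of them which have the same composition with $x$ differ by an element of $G$. Collecting terms, we get
\begin{equation}\label{eq:shape}
\psi_i(\gamma)=\Bigl[Z_i+\sum_{j:\,i_j=i}\beta_jp_j(\gamma)-t_iH\Bigr].
\end{equation}
Here $0\le t_i\le t_0$, the divisor $Z_i$ is fixed and effective, and the $\beta_j\in\Z[G]$ have non-negative coefficients. The functions $x_j=x\circ p_j$ are non-constant, and those with the same $i_j$ are distinct. Since $\nu p_j(\gamma)\sim H$, we may assume that no $\beta_j$ is a multiple of $\nu$. The total number $k$ of terms is positive and bounded, and there are boundedly many possibilities for the $\beta_j$. Put $d=\sum d_j$.

\emph{Step 2.} A rational function $f$ of bounded degree on $C_i$ lies in $\C(x)$. Otherwise $\C(x,f)$ would be a non-trivial subcover of $C_i$, of genus at most $(|G|-1)(\deg f-1)$ by Riemann's inequality. But such a subcover is branched at $M$ or more points, so its genus is at least $M/2-1$. It follows that an effective divisor linearly equivalent to a bounded multiple of $H$ is a pull-back from $\PP^1$.

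Apply this to the relation $\nu_l\psi_i(\gamma)=0$ at a general point $\gamma$. We find that $\nu_l\beta_j$ is a multiple of $\nu$ for each $l$. Consequently
\begin{equation}\label{eq:alpha}
\beta_j-\frac{\deg\beta_j}{|G|}\,\nu=\eta\alpha_j
\end{equation}
for a unique non-zero $\alpha_j\in\Lambda\otimes\Q$, where $\deg\beta_j$ is the sum of the coefficients.

\emph{Step 3.} In $\Q[G]$ the element $h$ is a multiple of $\eta$. So the components of $h\psi$ are the sums $\sum h\alpha_j\iota_ip_j$, in the rational vector space of maps $\Gamma\to J_i$ modulo constants. The degree with respect to $\Theta$ is a quadratic form on this space. By \eqref{eq:delta} the diagonal terms are $\delta Q(\alpha_j)d_j$. The mixed terms are bounded combinations of the numbers
\[
\deg(\iota_ip+\iota_ip')^*\Theta-\deg(\iota_ip)^*\Theta-\deg(\iota_ip')^*\Theta
=\deg p+\deg p'-\deg(p,p')^*\Delta,
\]
where $p\in Gp_j$ and $p'\in Gp_{j'}$ with $j\ne j'$ and $i_j=i_{j'}=i$, and where $\Delta$ is the diagonal of $C_i$. Since $x_j\ne x_{j'}$, comparison with the diagonal of $\PP^1$ gives $0\le\deg(p,p')^*\Delta\le|G|d$. This proves \eqref{eq:degree}. There are no mixed terms if the $i_j$ are distinct.

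\emph{Step 4.} Fix $\gamma\in\Gamma$ and $j$. Put $i=i_j$, and let $j'$ run through the indices with $i_{j'}=i$. Choose a regular $\chi$ with $\chi(\alpha_j)\ne0$, so that $\chi(\beta_j)\ne0$, and write $\chi(\sigma_l)=\zeta^{-e_l}$ with $0<e_l<N$. For a general $x_0\in\C$ put
\[
x'=\frac1{x-x_0},\qquad
\omega=\frac{(x-x_0)^{e}\,dx}{\prod y_l^{e_l}},\qquad e=\frac MN\sum e_l-2.
\]
The forms $x'^{\mu}\omega$ with $0\le\mu<k$ are holomorphic eigenforms for $\chi$. Away from $x_0$, the form $\omega$ vanishes to order $N-1-e_l$ at the marked points of index $l$, and nowhere else. As $\eta$ is unramified on $A$, the forms
\[
\psi_i^*(x'^{\mu}\omega)=\sum_{j'}\chi(\beta_{j'})\,(x'_{j'})^{\mu}\,p_{j'}^*\omega,\qquad x'_{j'}=x'\circ p_{j'},
\]
vanish at $\gamma$ to order at least $\ord_\gamma(\psi)-1$. Combine them using the coefficients of the polynomial $\prod_{j'\ne j}(X-x'_{j'})$, which are regular at $\gamma$. Only the term $j'=j$ survives, and we obtain
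\begin{equation}\label{eq:local}
\ord_\gamma(\psi)\le\bigl(1+\ord_{p_j(\gamma)}\omega\bigr)\ord_\gamma(p_j)+\sum_{j'\ne j}\ord_\gamma(x'_j-x'_{j'}).
\end{equation}
The first bracket is at most $N$.

\emph{Step 5.} Let $\kappa(\gamma)$ be the sum of the orders of contact at $\gamma$ between each $x_j$ and the other $x_{j'}$ with $i_{j'}=i_j$, and between each $x_j$ and the constants $x(z)$, $z\in Z_{i_j}$. Then $\sum_\gamma\kappa(\gamma)$ is at most a bounded multiple of $d$. If $\kappa(\gamma)>0$, then $\ord_\gamma(p_j)\le\kappa(\gamma)$ for some $j$, so $\ord_\gamma(\psi)\le(N+1)\kappa(\gamma)$ by \eqref{eq:local}. Such points contribute at most $c_0d$ to $\mult_0(\psi)$. Since $\delta$ grows with $M$, inequality \eqref{eq:degree} and the hypothesis on $\psi$ show that there is a point $\gamma\in\psi^{-1}(0)$ with $\kappa(\gamma)=0$.

At any such point, Step~2 and \eqref{eq:shape} imply that each $Z_i$ and each $\beta_jp_j(\gamma)$ is a pull-back from $\PP^1$. This has three consequences.

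First, we may take $Z_i=0$ in \eqref{eq:shape}, and we do so. Then $\kappa$ vanishes identically if the $i_j$ are distinct. Second, $|G|$ divides $\deg\beta_j$, so $\alpha_j\in\Lambda$ by \eqref{eq:alpha}. Thus we have a pattern $\tau$ from a finite set, and $\psi-\varphi_\tau\circ p$ is constant, because its composition with $\eta$ is. Third, $p_j(\gamma)$ is a marked point, since $\beta_j$ is not a multiple of $\nu$.

So the tuples $p(\gamma)$ with $\psi(\gamma)=0$ and $\kappa(\gamma)=0$ are marked and have a common colour $u$. There are $N^{r-1}M$ marked points of each index on each curve. By \eqref{eq:local}, the points $\gamma$ at which the index of some $p_j(\gamma)$ is bad for $\alpha_j$ contribute at most $\sum N^rMs(\alpha_j)d_j$ to $\mult_0(\psi)$. At the remaining points $p(\gamma)\in S_\tau^\circ(u)$. There Lemma~\ref{lem:lattice}(a) allows us to choose, for every $j$, a character such that $\omega$ does not vanish at $p_j(\gamma)$. Hence $\ord_\gamma(\psi)\le\min_j\ord_\gamma(p_j)=\ord_\gamma(p)$, and \eqref{eq:mult} follows.
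\end{proof}

\section{Rational Seshadri constants}

The simplest case of the construction, a hyperelliptic curve with two colours, is enough for Theorem~\ref{thm:rational}.

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Statements (i) and (ii) are equivalent by Prop.~\ref{prop:principal}. The Seshadri constant of a product is the minimum over the factors. For indecomposable principal polarizations it is $1$ in dimension one, $\frac43$ in dimension two \cite{Ste,BGS}, and $\frac32$ or $\frac{12}7$ in dimension three, both values being taken \cite{BS01}. In dimension $g\ge4$ it is less than $2$ only for hyperelliptic Jacobians \cite[Cor.~2]{GS}, where it equals $\frac{2g}{g+1}$ \cite[Thm.~7]{Deb}. It remains to realize every rational $t\ge2$. As $\eps(2L)=2\eps(L)$, we may assume $2\le t<4$.

Write $t=4g/m$ with $m$ even and $g$ large. Then $g+1\le m\le2g$. Take $N=2$, $r=n=1$, $T=\Z/2$ and $M=2g+2$. So $C$ is hyperelliptic of genus $g$, and we have $\Lambda=\Z$, $Q(\alpha)=\alpha^2$, $s(\alpha)=0$ and $\delta=4g$. Give colour $0$ to $m$ of the Weierstrass points, and colour $1$ to the other $2g+2-m\le m$. The points of colour $0$ have the same image in $A$, so $\eps(L)\le4g/m=t$.

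Suppose that $\deg\psi^*L<t\mult_0(\psi)$, and apply Prop.~\ref{prop:reduction} with $t_0=4$. If $k=1$ and $\alpha_1=\pm1$, then $\deg\psi^*L\ge4gd_1$ and $\mult_0(\psi)\le md_1$, a contradiction. In all other cases $W=\sum\alpha_j^2d_j\ge2\min d_j$, and hence
\[
\mult_{S^\circ_\tau(u)}(p)\le(2g+2)\min d_j\le(g+1)W.
\]
The Seshadri quotient of $\psi$ is then at least $(4g-c_0)/(g+1+c_0)$, which exceeds $t$ for large $g$. So $\eps(L)=t$.
\end{proof}

\section{Products of general covers}

The next result says that, for general branch points, a volume inequality on a product of the $C_i$ implies the corresponding inequality for curves, up to a small error. We differentiate with respect to the branch points, following the method of \cite{EKL} and its use for many points in \cite{Kue}.

\begin{proposition}\label{prop:differentiate}
Assume that the branch points of $C_1,\dots,C_n$ are algebraically independent over $\Q$. Let $S$ be a set of marked tuples in $Y=C_{i_1}\times\dots\times C_{i_k}$, each of which lies over $k$ distinct branch points. Let $\ell_1,\dots,\ell_k>0$ satisfy $|S|<k!\prod\ell_j$. Then for every $p:\Gamma\to Y$ with all $d_j=\deg p_j$ positive, and every integer $v\ge1$,
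\[
\mult_S(p)\le\sum\ell_jd_j+|G|^k\Bigl(\frac1v\sum\ell_j+kv^k\Bigr)\sum d_j.
\]
\end{proposition}

\begin{proof}
After decreasing the $\ell_j$ slightly, we may assume that they are rational. Let $\mathcal R=\C[x_j,y_{jl}]$ be the coordinate ring of the affine part of $Y$. For large and divisible $\mu$, a dimension count gives a non-zero $f\in\mathcal R$ which vanishes to order at least $\mu$ on $S$ and has poles of order at most $\mu\ell_j/|G|$ along $x_j=\infty$.

For each branch point $a$ choose a derivation $\partial_a$ of the field $\C$ which sends $a$ to $1$ and the other branch points to $0$. Extend it to $\C(Y)$ by $\partial_ax_j=0$. Then $\partial_ay_{jl}$ is either $0$ or $-y_{jl}/(N(x_j-a))$. So the derivation
\[
D_a=\prod_j(x_j-a)\cdot\partial_a
\]
preserves $\mathcal R$ and the ideals $(y_{jl})$, and it raises each pole order by at most one. The maximal ideal of a marked tuple is generated locally by some of the $y_{jl}$. Hence $D_a$ does not lower vanishing orders on $S$.

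Let $z\in\{0,1,\dots,\infty\}$ be the least number of operators $D_a$ that must be applied to $f$ in order to get a function not vanishing identically on $p(\Gamma)$. Counting zeros and poles on $\Gamma$ gives
\begin{equation}\label{eq:zeros}
\mu\mult_S(p)\le\sum(\mu\ell_j+|G|z)\,d_j.
\end{equation}
The norm $F=\prod_{\sigma\in G^k}\sigma^*f$ is a non-zero polynomial in $x_1,\dots,x_k$ of total degree at most $|G|^{k-1}\mu\sum\ell_j$. It is a multiple of $f$, and no $x_j$ is constant on $p(\Gamma)$. By the Leibniz rule, all derivatives of $F$ of order less than $z$ with respect to the $\partial_a$ therefore vanish on $p(\Gamma)$.

Let $\mathbf a=(a_1,\dots,a_k)$ lie under a point of $S\cap p(\Gamma)$. As the $a_j$ are distinct, every polynomial $P$ satisfies
\[
\partial_{a_j}\bigl(P(\mathbf a)\bigr)=(\partial_{a_j}P)(\mathbf a)+\frac{\partial P}{\partial x_j}(\mathbf a).
\]
Induction on the number of $x$-derivatives now shows that all mixed derivatives of $F$ of order less than $z$ vanish at $\mathbf a$. In particular $\mult_{\mathbf a}F\ge z$.

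Choose a maximal family of such points $\mathbf a$ in which no branch point occurs twice. If it has fewer than $v^k$ members, then every point of $S\cap p(\Gamma)$ has a coordinate over one of at most $kv^k$ branch points. Then $\mult_S(p)\le kv^k|G|\sum d_j$, and we are done. Otherwise $F$ has multiplicity at least $z$ at $v^k$ points whose coordinates are algebraically independent. By specialization, some non-zero polynomial of degree at most $\deg F$ has multiplicity at least $z$ on the grid $\{1,\dots,v\}^k$. The multiplicities of such a polynomial on the grid add up to at most $v^{k-1}\deg F$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. Thus $z\le\deg F/v$, and \eqref{eq:zeros} gives the assertion.
\end{proof}

\section{Irrational Seshadri constants}

We turn to the proof of Theorem~\ref{thm:roots}. Replacing $n$ by an odd multiple, we may assume that $n$ is as large as we wish. After $n$ we will choose three more large parameters $q$, $r$ and $m$, in this order.

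Let $q$ be a power of $2$. Fix a positive rational multiple $D_0$ of $1/t$ with $D_0^n\in\Z$, and let $D$ be an integer multiple of $D_0$ closest to $q/(n+\frac12)$. Put
\[
N=q^n,\qquad R=n!\,D^n,\qquad b=\frac qD,\qquad\theta=\frac RN=\frac{n!}{b^n}\,.
\]
As $q\to\infty$ we have $b\to n+\frac12$ and $R\to\infty$, so Theorem~\ref{thm:nagata} applies to $R$.

\paragraph{\it The colours.}
Let $T$ be the $\Z/N$-module with generators $u_\rho$ and $v_{\rho i}$, for $1\le\rho\le R$ and $1\le i\le n$, and relations
\[
v_{\rho1}+\dots+v_{\rho n}=0.
\]
We call the component of a colour in the span of the $v_{\rho i}$ its \emph{tag}. Let $\alpha\mapsto\bar\alpha$ be the augmentation $\Lambda\to\Z/N$.

A \emph{window} is a pair $(l,\lambda)$, where $1\le l\le r$ and $\lambda$ is a linear form on the free $\Z/N$-module $\Lambda/(1-\sigma_l)\Lambda$. We take $m$ copies of every such pair, and denote by $w$ the resulting number of windows. Each window contributes to the colour list of $C_i$ the $Rq$ entries $(l,c)$ given by
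\begin{equation}\label{eq:colours}
c(\alpha)=\bigl(\lambda(\alpha)+e\,q^{i-1}\bar\alpha\bigr)u_\rho+\bar\alpha\,v_{\rho i},
\qquad1\le\rho\le R,\quad0\le e<q.
\end{equation}
Thus $rM=wRqN$. Put
\[
\ell=wDN^r.
\]
Then each $C_i$ has $Rb\ell$ marked points. Let $\pm\tau_0$ be the two patterns $((1,1),\dots,(n,1))$ and $((1,-1),\dots,(n,-1))$, and let $V=C_1\times\dots\times C_n$.

\begin{proposition}\label{prop:exact}
We have $|S_{\tau_0}(0)|=n!\,\ell^n$. The branch points and arcs can be chosen so that the branch points are algebraically independent over $\Q$ and
\[
\mult_{S_{\tau_0}(u)}(p)\le\ell\sum\deg p_i
\]
for all $u\in T$ and all non-constant $p:\Gamma\to V$.
\end{proposition}

\begin{proof}
For each $i$ fix a window $(l_i,\lambda_i)$ and an element $\sigma^{(i)}$ of $G/\langle\sigma_{l_i}\rangle$. Consider the tuples $(\sigma^{(i)}\tilde a_i)$, where $a_i$ is a branch point of $C_i$ belonging to the chosen window. Call this set of tuples a \emph{box}. If $a_i$ lies in the block labelled $(\rho_i,e_i)$, then the colour of the tuple is
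\[
\sum_i\bigl(\lambda_i(\sigma^{(i)})+e_iq^{i-1}\bigr)u_{\rho_i}+\sum_iv_{\rho_ii}.
\]
The tag is zero exactly when all $\rho_i$ are equal, and otherwise it determines the $\rho_i$. Once the $\rho_i$ are given, the colour determines the digits $e_i$. So for any $u$ there are at most $R$ solutions $(\rho_i,e_i)_i$ of colour $u$ in the box, and two solutions differ in every coordinate. For $u=0$ there are exactly $R$, since $\sum e_iq^{i-1}$ runs through $\Z/N$. There are $(wN^{r-1})^n$ boxes, and each solution accounts for $N^n$ tuples. Hence $|S_{\tau_0}(0)|=R(wN^r)^n=n!\,\ell^n$.

We now separate the boxes by a degeneration. For each curve assign distinct points $z\in\C$ to the windows, and very general numbers $c\in\C^*$ to the entries of the colour list. For a small parameter $\epsilon\ne0$, let the block of an entry consist of the roots of $(x-z)^N=\epsilon^Nc$. Choose the arc so that it runs through the branch points of each window inside a small disc around $z$.

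Blow up the points $(x,\epsilon)=(z,0)$. The branch points extend to disjoint sections, which meet the exceptional line $P_z$, with coordinate $\xi=(x-z)/\epsilon$, at the roots of $\xi^N=c$. All other components of the divisor of $f_l$ have multiplicity divisible by $N$. So by normalization we get a projective family $\mathcal C_i$ over an \'etale neighbourhood of $\epsilon=0$, as a $G$-cover branched only along these sections. The marked points extend to sections through smooth points of the fibres. Over $P_z$ lie $N^{r-1}$ disjoint cyclic covers of degree $N$, totally ramified at the marked points. By the choice of the arc, the points $\tilde a$ of the window all specialize to the same one of these covers. Thus the boxes are precisely the sets of marked tuples lying on one component of the central fibre of the fibre product of the $\mathcal C_i$.

Let $\mathcal H_i$ be the pull-back to $\mathcal C_i$ of a sum of $w$ sections, one through each $P_z$. It has degree $wN^r$ on the fibres. Blow up the fibre product along the sections given by $S_{\tau_0}(u)$, with exceptional divisor $\mathcal E$. We claim that
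\[
D\sum\mathcal H_i-\mathcal E
\]
is nef on the central fibre. This is clear on components without marked tuples. On the component containing a box, consider the finite map $\pi=(\xi_1^N,\dots,\xi_n^N)$ to $(\PP^1)^n$. It satisfies $\pi^*\mathcal O(1,\dots,1)=N\sum\mathcal H_i$, and at marked tuples it has ramification index $N$ in each factor. It maps the tuples of colour $u$ into a set $S'$ of $R$ very general points, because different solutions share no block. For a curve $p$ in this component, Theorem~\ref{thm:nagata} gives
\[
DN\deg p^*\textstyle\sum\mathcal H_i\ge\mult_{S'}(\pi\circ p)\ge N\mult_{S_{\tau_0}(u)}(p),
\]
which proves the claim. So the class is nef for very general $\epsilon$, and this is the required inequality.

Finally, the configurations of branch points, with a point $\tilde a$ chosen over each, form a finite \'etale cover of the configuration space. On the connected component containing our example, the $\tilde a$ always come from arcs, since arcs can be transported along paths. At a very general point of this component the inequality persists, and the branch points are algebraically independent.
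\end{proof}

To count the marked tuples for the other patterns we need a moment estimate.

\begin{lemma}\label{lem:moments}
Let $B_\rho$ and $\omega_\rho$, for $1\le\rho\le R$, be independent random variables, where $B_\rho\in\{0,1\}$ has mean $1/N$ and $\omega_\rho$ is uniform on the $N$-th roots of unity. Put $Z=b\sum B_\rho\omega_\rho$ and $B=\sum B_\rho$. If $n$ is large, and $q$ is large in terms of $n$, then
\[
\E|Z|^k<k!\quad\text{for all }k\ge1,\ k\ne n,\qquad\text{and}\qquad
\E\bigl(|Z|^n\mathbf 1_{B\ge2}\bigr)<\tfrac18\,n!\,.
\]
\end{lemma}

\begin{proof}
We have $\E e^{2|Z|}\le\exp(\theta e^{2b})$, which stays bounded as $q\to\infty$. This settles all $k$ beyond a bound depending only on $n$. For the remaining $k$ we let $q\to\infty$. As $B=j$ has probability at most $\theta^j/j!$, dominated convergence reduces us to the numbers
\[
P_j(k)=\frac{\theta^j}{j!}\,\frac{b^k}{k!}\,\E|U_j|^k,\qquad b=n+\tfrac12,\quad\theta=n!/b^n,
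\]
where $U_j$ is a sum of $j$ independent uniform points of the unit circle. We must show that for large $n$ one has $\sum_{j\ge1}P_j(k)<1$ for all $k\ne n$, and $\sum_{j\ge2}P_j(n)<\frac18$.

Stirling's formula gives $\theta e^b\sim\sqrt{2\pi n}$. Since $|U_j|\le j$, for every fixed $z>0$ we have
\begin{equation}\label{eq:chernoff}
P_j(k)\le\frac{(\theta e^{zb})^j}{j!}\,z^{-k},\qquad\theta e^{zb}=O\bigl(\sqrt n\,e^{(z-1)n}\bigr).
\end{equation}
Hence each of the following quantities is exponentially small in $n$, uniformly in the given range:
\[
\begin{array}{c|c|c|c}
\text{quantity}&\text{range}&z&\text{inequality used}\\\hline
\sum_{j\ge2}P_j(k)&k\le3n/2&3/4&3\log(4/3)<1\\
P_1(k)&k\ge3n/2&3/2&3\log(3/2)>1\\
\sum_{j\ge3}P_j(k)&k\le5n/2&5/6&5\log(6/5)<1\\
P_2(k)&k\ge5n/2&5/4&5\log(5/4)>1
\end{array}
\]
This proves the assertion for $k=n$, and it leaves one quantity in each of three ranges.

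For $k\le3n/2$ and $k\ne n$ we have $P_1(k)=n!\,b^{k-n}/k!\le1-\frac1{2n+2}$.

For $3n/2\le k\le5n/2$ we use $(2b)^k/k!\le e^{2b}/\sqrt{2\pi k}$ and
\[
\E|U_2|^k=\frac{2^k}\pi\int_{-\pi/2}^{\pi/2}\cos^k\phi\,d\phi\le2^k\sqrt{\frac2{\pi k}}\,.
\]
They give $P_2(k)\le(\theta e^b)^2/(2\pi k)\le\frac23+o(1)$.

For $k\ge5n/2$ we have to bound $\sum_{j\ge3}P_j(k)$. Put $w_a=\theta(b/2)^{2a}/a!^2$ and $\gamma_a=4^aa!^2/(2a)!$. Expanding $|U_j|^{2a}$ yields
\[
P_j(2a)=\frac{\gamma_a}{j!}\sum_{a_1+\dots+a_j=a}w_{a_1}\cdots w_{a_j}.
\]
The differences $\gamma_{a+1}-\gamma_a=\gamma_a/(2a+1)$ decrease, so $\gamma_a\le\gamma_{a_1}+\dots+\gamma_{a_j}$. Moreover $\gamma_aw_a=n!\,b^{2a-n}/(2a)!\le1$. Therefore
\[
P_j(2a)\le\frac{W^{j-1}}{(j-1)!},\qquad\text{where}\quad W=\sum_{a\ge0}w_a=\theta I_0(b).
\]
The Bessel function satisfies $I_0(b)\sim e^b/\sqrt{2\pi b}$, so $W\to1$. By the Cauchy--Schwarz inequality, the same bound holds for odd $k$ with an extra factor $\sqrt{1+1/k}$. Thus $\sum_{j\ge3}P_j(k)\le e-2+o(1)<1$.
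\end{proof}

\begin{proposition}\label{prop:count}
Let $n$ be odd and large, and let $q$ be large in terms of $n$. There is $0<\kappa<1$, independent of $r$ and $m$, such that for every pattern $\tau\ne\pm\tau_0$ of length $k$ and every $u\in T$,
\[
|S_\tau(u)|<k!\prod_{j=1}^k(1-\kappa)\,Q(\alpha_j)\,\ell.
\]
\end{proposition}

\begin{proof}
Let $\chi$ be a uniformly random character of $T$, and put
\[
X_{i,\alpha}=\frac1{Q(\alpha)\ell}\sum\chi\bigl(c_a(\alpha\sigma)\bigr),
\]
the sum being over the marked points $\sigma\tilde a$ of $C_i$ whose index is good for $\alpha$. By orthogonality of characters,
\begin{equation}\label{eq:fourier}
\frac{|S_\tau(u)|}{\prod Q(\alpha_j)\ell}=\E\Bigl(\overline{\chi(u)}\prod_jX_{i_j,\alpha_j}\Bigr).
\end{equation}

Write $\alpha=d\alpha'$ with $\alpha'$ indivisible and $d\ge1$. If $l$ is good, then $\alpha'\sigma$ is non-zero modulo $2$ in $\Lambda/(1-\sigma_l)\Lambda$. So $\lambda(\alpha\sigma)$ is equidistributed in $d\cdot\Z/N$ as $\lambda$ varies. Summing \eqref{eq:colours} over $\lambda$ first, and recalling that there are $Rb\ell$ marked points, we get
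\[
X_{i,\alpha}=\Bigl(1-\frac{s(\alpha)}r\Bigr)\frac b{Q(\alpha)}\sum_{\rho=1}^R\mathbf 1_{\chi(du_\rho)=1}\;\chi(v_{\rho i})^{\bar\alpha}.
\]
For $\alpha\in\pm G$ this is distributed like $Z$ in Lemma~\ref{lem:moments}, with $B_\rho=\mathbf 1_{\chi(u_\rho)=1}$.

For any other $\alpha$ put $Q=Q(\alpha)$. Then $Q\ge\frac32$ and $Q\ge d$ by Lemma~\ref{lem:lattice}(b). The events $\chi(du_\rho)=1$ are independent and have probability at most $Q/N$. As $Q(e^{y/Q}-1)$ decreases in $Q$ for $y>0$, we obtain
\[
\E e^{5|X_{i,\alpha}|/4}\le\exp\bigl(\theta Q(e^{5b/(4Q)}-1)\bigr)\le\exp\bigl(\tfrac32\theta e^{5b/6}\bigr)\le2,
\]
where the last step holds for large $n$ and $q$ by \eqref{eq:chernoff}. Hence $\E|X_{i,\alpha}|^k\le(\frac45)^kk!$ for all $k\ge1$.

Since $Z$ is bounded, $(\E|Z|^k/k!)^{1/k}$ tends to $0$. By Lemma~\ref{lem:moments} its supremum over $k\ne n$ is therefore less than $1$, and this supremum does not depend on $r$ or $m$. H\"older's inequality in \eqref{eq:fourier} now settles all patterns of length $k\ne n$.

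Let $k=n$. We have $\E|Z|^n\le\theta b^n+\frac18n!=\frac98n!$. If some $\alpha_j\notin\pm G$, then H\"older's inequality bounds \eqref{eq:fourier} by $\frac45\cdot\frac98\,n!=\frac9{10}\,n!$.

Suppose finally that $k=n$ and all $\alpha_j\in\pm G$, so that $\bar\alpha_j=\pm1$. We claim that $v_\rho:=\sum_j\bar\alpha_jv_{\rho i_j}$ is non-zero, unless $\tau$ has the form
\begin{equation}\label{eq:twisted}
((1,\sigma^{(1)}),\dots,(n,\sigma^{(n)}))\quad\text{or}\quad((1,-\sigma^{(1)}),\dots,(n,-\sigma^{(n)})),\qquad\sigma^{(i)}\in G.
\end{equation}
Indeed, if $v_\rho=0$, then the $n$ integers $\sum_{i_j=i}\bar\alpha_j$ are congruent modulo $N>2n$, hence equal. Their sum is odd because $n$ is odd, and it has absolute value at most $n$. So they are all $1$ or all $-1$, which gives \eqref{eq:twisted}. The patterns \eqref{eq:twisted} differ from $\pm\tau_0$ only by an automorphism of $V$, which preserves degrees and matches the sets $S_\tau(u)$. \emph{We identify them with $\pm\tau_0$}, in the statement of this proposition and below.

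So we may assume $v_\rho\ne0$ for all $\rho$. On the event that $B=B_\rho=1$, the product in \eqref{eq:fourier} equals $b^n\chi(v_\rho)$. The values of $\chi$ on tags are independent of the $B_\rho$. So this event contributes zero unless $v_\rho$ is the tag of $u$, which happens for at most one $\rho$. Therefore \eqref{eq:fourier} is at most
\[
\frac{b^n}N+\frac{n!}8=\Bigl(\frac1R+\frac18\Bigr)n!\le\frac9{10}\,n!\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Fix $n$, $q$ and $\kappa$ as in Prop.~\ref{prop:count}, and fix $r\ge2RbN/\kappa$. Then
\[
N^rM=\frac{RbN}r\,\ell\le\frac\kappa2\,\ell.
\]
For each $m$ choose the curves as in Prop.~\ref{prop:exact}, and let $(A,L)$ be the polarized abelian variety of Section~\ref{sec:covers}. We show that for large $m$
\[
\eps(L)=\frac\delta\ell=\frac{N^r(N-1)^r}{2D}\Bigl(RqN-\frac2w\Bigr).
\]
This number is a rational multiple of $t$. So the theorem follows on replacing $L$ by a multiple and applying Prop.~\ref{prop:principal}.

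The bundle $\varphi_{\tau_0}^*L$ is an exterior product of bundles of degree $\delta$, so $\varphi_{\tau_0}$ is finite and $(\varphi_{\tau_0}^*L)^n=n!\,\delta^n$. The $n!\,\ell^n$ points of $S_{\tau_0}(0)$ have the same image in $A$. Thus $\eps(L)\le\delta/\ell$ by \eqref{eq:volume}.

Suppose that some $\psi:\Gamma\to A$ has Seshadri quotient less than $\delta/\ell$. This number is bounded independently of $m$, while $M$, $\delta$ and $\ell$ tend to infinity with $m$. So Prop.~\ref{prop:reduction} applies for large $m$, with $\mathcal P$ and $c_0$ independent of $m$. Let $\tau$, $u$, $p$ be as provided there.

If $\tau=\pm\tau_0$, then the $i_j$ are distinct and $s(\alpha_j)=0$. Since $S_{-\tau_0}(u)=S_{\tau_0}(-u)$, Prop.~\ref{prop:exact} gives $\mult_0(\psi)\le\ell\sum d_j$. As $\deg\psi^*L\ge\delta\sum d_j$, this is a contradiction.

Otherwise, by Prop.~\ref{prop:count} we can apply Prop.~\ref{prop:differentiate} to $S^\circ_\tau(u)$ with $\ell_j=(1-\kappa)Q(\alpha_j)\ell$ and $v=\lfloor\ell^{1/(k+1)}\rfloor$. Put $W=\sum Q(\alpha_j)d_j\ge\sum d_j$. We get
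\[
\mult_{S^\circ_\tau(u)}(p)\le(1-\kappa+o(1))\,\ell W
\]
as $m\to\infty$, uniformly in $\psi$, because $\mathcal P$ is finite. By Lemma~\ref{lem:lattice}(c) and the choice of $r$, inequalities \eqref{eq:degree} and \eqref{eq:mult} then give
\[
\frac{\deg\psi^*L}{\mult_0(\psi)}\ge\frac{\delta-c_0}{(1-\frac\kappa2+o(1))\,\ell}\,.
\]
For large $m$ this exceeds $\delta/\ell$, which is again a contradiction.
\end{proof}

\begin{remark}\label{rem:even}
The parity of $n$ is essential for this argument. If $n$ is even, then $\E|X_{i,1}|^n$ is the left-hand side of \eqref{eq:fourier} for $u=0$ and the pattern with $n/2$ entries $(i,1)$ and $n/2$ entries $(i,-1)$. By H\"older's inequality one of these patterns has at least as many tuples of colour zero as $\tau_0$, whatever the colours are. We do not know whether Theorem~\ref{thm:roots} holds for all even $n$.
\end{remark}

\end{document}
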